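\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Pu}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Evans--Krylov Theorem]{The Evans--Krylov Theorem and Nondivergence H\"ormander Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fully nonlinear equation
$$F(X^2u,Xu,u,x)+X_0u=0,$$
where the vector fields $X_0,\dots,X_m$ satisfy H\"ormander's condition, and $F$ is uniformly elliptic in the horizontal Hessian $X^2u$ and H\"older continuous in $x$. We show that continuous viscosity solutions have a H\"older continuous horizontal gradient. If $F$ is concave or convex in $X^2u$, or if $m\le2$, they are classical solutions, and $X_iX_ju$ and $X_0u$ are H\"older continuous. The step and the ellipticity ratio are arbitrary. This extends the theorems of Evans--Krylov and of Nirenberg to all Carnot groups and to kinetic equations.
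\end{abstract}

\maketitle

\section{Introduction}

Let $X_0,X_1,\dots,X_m$, $m\ge1$, be smooth real vector fields on an open set $\Omega\subset\R^n$. The drift $X_0$, which may vanish, has weight $w(0)=2$, and the other fields have weight $w(i)=1$. For a word $I=(i_1,\dots,i_k)$ put $X_I=X_{i_1}\cdots X_{i_k}$ and $w(I)=\sum w(i_j)$. We assume H\"ormander's condition: for some $s\ge2$, the commutators of weight at most $s$ span $\R^n$ at every point. Write $Xu=(X_iu)_{i=1}^m$ and $X^2u=\frac12(X_iX_ju+X_jX_iu)_{i,j=1}^m$. Our subject is the equation
\begin{equation}\label{eq}
F(X^2u,Xu,u,x)+X_0u=0\quad\text{in }\Omega .
\end{equation}

The control distance $d(x,y)$ is the infimum of those $\delta$ for which a curve $\gamma:[0,1]\to\Omega$ with $\gamma'=\sum_{i=0}^m c_i(t)X_i(\gamma)$ and $|c_i|\le\delta^{w(i)}$ joins $x$ to $y$. Its balls are denoted by $B(x,r)$. Fix $0<\lambda\le\Lambda$. Let $\A$ be the set of symmetric $m\times m$ matrices with $\lambda I\le A\le\Lambda I$, and put $\Pu^+(M)=\max_{A\in\A}\tr AM$ and $\Pu^-(M)=\min_{A\in\A}\tr AM$. We require, for all values of the arguments,
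\begin{align}
F(M,p,z,x)-F(M',p',z',x)&\le\Pu^+(M-M')+\Lambda(|p-p'|+|z-z'|),\label{F1}\\
|F(M,p,z,x)-F(M,p,z,y)|&\le\big(\Lambda(|M|+|p|+|z|)+\kappa\big)\,d(x,y)^\alpha,\label{F2}
\end{align}
and $|F(0,0,0,x)|\le\kappa$. Bellman and Isaacs operators with uniformly elliptic, bounded and uniformly H\"older continuous coefficients are of this type.

A continuous function $u$ is a viscosity solution if $F(X^2\phi,X\phi,u,x)+X_0\phi\ge0$ at every local maximum of $u-\phi$ with $\phi$ smooth, and the opposite inequality holds at every local minimum. The norm of $C_X^{\ell,\alpha}$ is the sum over $w(I)\le\ell$ of the $C^\alpha$ norms of $X_Iu$ with respect to $d$. Derivatives are taken along integral curves.

The aim of this paper is to show that viscosity solutions of \eqref{eq} have the same interior regularity as in the uniformly elliptic case.

\begin{thm}\label{main}
There is $\alpha_*=\alpha_*(m,s,\lambda,\Lambda)\in(0,1)$ with the following property. Let $0<\alpha<\alpha_*$, let $F$ be as above, let $u$ be a bounded viscosity solution of \eqref{eq}, and let $\Omega'\Subset\Omega$.
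\begin{enumerate}
\item[(i)] We have $\|u\|_{C_X^{1,\alpha}(\Omega')}\le C(\|u\|_{L^\infty(\Omega)}+\kappa)$.
\item[(ii)] If $F$ is concave in $M$, or convex in $M$, or if $m\le2$, then
$$\|u\|_{C_X^{2,\alpha}(\Omega')}\le C(\|u\|_{L^\infty(\Omega)}+\kappa),$$
and \eqref{eq} holds at every point.
\end{enumerate}
The constant $C$ depends only on the vector fields, $\Omega$, $\Omega'$, $\lambda$, $\Lambda$ and $\alpha$.
\end{thm}

Part (ii) is a case of a transfer principle. Let $\F$ be a family of functions $G(M)$ which satisfy
\begin{equation}\label{ell}
G(M)-G(M')\le\Pu^+(M-M').
\end{equation}
We call $\F$ a \emph{Liouville class} of exponent $\alpha_0>0$ if two conditions hold. First, $\F$ is closed under locally uniform limits and under the maps $G\mapsto t^{-1}G(M_0+t\,\cdot)+c$, $t>0$. Second, if $G\in\F$ and $\alpha<\alpha_0$, then every viscosity solution of $G(D^2W)=0$ in $\R^m$ with $|W(x)|\le C(1+|x|)^{2+\alpha}$ is a polynomial of degree at most two.

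\begin{thm}\label{transfer}
Let $\F$ be a Liouville class, and suppose that $F(\cdot,p,z,x)\in\F$ for all $p,z,x$. Then the conclusion of Theorem~\ref{main}(ii) holds, with $\alpha_*$ and $C$ depending also on $\F$.
\end{thm}

For $X_i=\partial_i$, Theorem~\ref{main} is due to Evans~\cite{Ev}, Krylov~\cite{Ky} and Caffarelli~\cite{Ca}. In two variables it is due to Nirenberg~\cite{Ni}, and to Andrews~\cite{An} for parabolic equations. For general H\"ormander fields, the $C_X^{2,\alpha}$ estimate for \emph{linear} equations is due to Bramanti and Zhu~\cite{BZ}. For fully nonlinear equations there are maximum and comparison principles~\cite{BG}, and H\"older bounds for entire solutions on the Heisenberg group~\cite{FV}. Harnack inequalities for measurable coefficients were obtained under restrictions of Cordes--Landis type in~\cite{GuT,AGT,AT}. For the kinetic operator that restriction was removed in 2026; see Hao and Zhang~\cite{HZ}, Loher, Mooney and Mouhot~\cite{LMM}, and~\cite{L6}. Those works concern the H\"older continuity of $u$ itself. To our knowledge, Theorem~\ref{main}(ii) was open even on the first Heisenberg group, and even for $\partial_tu+v\cdot\nabla_xu=F(D_v^2u)$.

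Our starting point is the paper of Rios~\cite{Ri}. He carried the perturbation theorem of Fefferman, Kenig and Pipher~\cite{FKP} over to nondivergence operators by using an adjoint solution as the underlying weight, building on~\cite{Ba,FS}. In this way a Carleson condition on the difference of two coefficient matrices yields a reverse H\"older inequality. We apply this scheme in the interior, and compare a measurable matrix with its own averages against the adjoint solution. These averages form a bounded martingale, so the Carleson condition holds automatically. The outcome is an $L^q$ bound for adjoint solutions and, by the method of Krylov and Safonov~\cite{KS}, a linear H\"older estimate. That estimate is only a tool here. We prove it because we need it for all free systems of vector fields.

The nonlinear step is a Liouville theorem on nilpotent groups: an entire solution of growth slightly above two is affine in all nonhorizontal variables. This leaves a Euclidean equation, and concavity is used only there. Freezing a matrix-valued measure at its average goes back to De Philippis and Rindler~\cite{DR}. Differentiating layer by layer from the center is an idea of Capogna~\cite{Cp}, and the iteration of difference quotients is that of~\cite[\S5.3]{CC}. The blow-up argument follows Serra~\cite{Se}.

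\begin{rem}
The Euclidean proof rests on the fact that pure second derivatives of $u$ are subsolutions of the linearized equation. For $X_i^2u$, commutator terms of top order destroy this argument. Some hypothesis on $F$ is needed in (ii) when $m\ge5$. Indeed, the nonclassical solution of~\cite{NTV}, regarded as a function of the horizontal coordinates, solves a uniformly elliptic equation on every Carnot group with $m\ge5$.
\end{rem}

\section{Preliminaries}

The notation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. Unless stated otherwise, constants depend only on $\lambda$, $\Lambda$ and the vector fields near a fixed base point. All points considered lie near the base point, and a radius is \emph{small} if it is less than such a constant. Lebesgue measure is written $|E|$, and $\|\mu\|$ is the total variation of $\mu$.

For $A\in\A$ and $b\in\R^m$ with $|b|\le\Lambda$, put
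$$L_{A,b}\phi=\tr(AX^2\phi)+b\cdot X\phi+X_0\phi,\qquad \M^+\phi=\max_{A,b}L_{A,b}\phi,\qquad \M^-\phi=\min_{A,b}L_{A,b}\phi .$$
A \emph{supersolution} is a continuous function with $\M^-u\le0$ in the viscosity sense.

\subsection{Lifting and Approximation}

Consider the Lie algebra generated by $Y_0,\dots,Y_m$, with the sole relation that commutators of weight greater than $s$ vanish. Fix a basis $\{Y_a\}$ of commutators that contains the generators. Let $\G=(\R^N,\circ)$ be the corresponding group, with exponential coordinates $\xi=\sum\xi_ae_a$, and regard the $Y_a$ as left invariant fields. The time-one flow of $\sum\zeta_aY_a$ is $\xi\mapsto\xi\circ\zeta$. Put
$$\delta_r\xi=(r^{w(a)}\xi_a)_a,\qquad\|\xi\|=\max_a|\xi_a|^{1/w(a)},\qquad Q=\sum_a w(a)\ge3 .$$
In computing the degree of a polynomial on $\G$, the variable $\xi_a$ has degree $w(a)$.

We use the lifting theorem of Rothschild and Stein~\cite{RS}; the case with drift is proved in~\cite{BBP}. It gives, near any point, fields $\tilde X_i=X_i+\sum_l\lambda_{il}(x,h)\partial_{h_l}$ on $\R^n\times\R^{N-n}$ whose commutators $\tilde X_a$ form a basis at each point. It is enough to prove our theorems for these fields, for the following reasons.

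Control curves project and lift with the same controls. Hence \eqref{F2} persists after lifting, and a $C^{\ell,\alpha}_{\tilde X}$ bound for $\tilde u(x,h)=u(x)$ gives a local $C_X^{\ell,\alpha}$ bound for $u$. Moreover, $\tilde u$ is a viscosity solution. To see this, let $\tilde u-\phi$ have a local maximum at $(x_0,h_0)$, and add $\eps|h-h_0|^2$ to $\phi$. Then $\psi(x)=\min_{h\text{ near }h_0}\phi(x,h)$ is smooth, and $u-\psi$ has a local maximum at $x_0$. At $(x_0,h_0)$ the first derivatives of $\phi$ and $\psi$ agree, and $\tilde X^2\phi\ge X^2\psi$. Now let $\eps\to0$. Minima are treated in the same way.

From now on the fields are the lifted ones, and we drop the tildes. Put $\Phi_y(\xi)=\exp(\sum\xi_aX_a)(y)$ and $\Phi_{y,r}=\Phi_y\circ\delta_r$. The following facts are from~\cite{RS,NSW,BBP}; see~\cite[\S\S3.1--3.2]{BZ}.

\begin{enumerate}
\item[(A1)] The map $\Phi_y$ depends smoothly on $y$ and is a diffeomorphism on a fixed neighborhood of $0$, with Jacobian $J_y\approx1$. We have $d(y,\Phi_y\xi)\approx\|\xi\|$. Thus $|B(y,r)|\approx r^Q$ and $|x-y|\lesssim d(x,y)$. Also, $x=\Phi_y(\xi)$ if and only if $y=\Phi_x(-\xi)$.
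\item[(A2)] The pullback of $r^{w(a)}X_a$ by $\Phi_{y,r}$ is $Y_a+O(r)$, in every $C^k$ norm on bounded sets, uniformly in $y$.
\end{enumerate}
Statement (A2) is the approximation theorem after rescaling. Let $x=\Phi_{y,r}\xi$. By (A2), $\Phi_{y,r}^{-1}\Phi_{x,r}\zeta\to\xi\circ\zeta$ as $r\to0$, in $C^1$ and uniformly on bounded sets. Together with (A1), this gives, on each bounded set and for $r$ sufficiently small,
\begin{equation}\label{dist}
r|\xi-\xi'|\lesssim d(\Phi_{y,r}\xi,\Phi_{y,r}\xi')\lesssim r|\xi-\xi'|^{1/s},
\end{equation}
with constants depending on the set.

Transporting a fixed function by $\Phi_{x,r}$ gives \emph{cutoffs at scale $r$}, which satisfy $|X_I\eta|\le C_Ir^{-w(I)}$. By (A2), for small $R$ the function $\phi_0=\lambda^{-1}\xi_1^2\circ\Phi_x^{-1}$ satisfies
\begin{equation}\label{phi0}
0\le\phi_0\lesssim R^2,\qquad\M^-\phi_0\ge1\qquad\text{on }\overline B(x,R).
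\end{equation}

\subsection{Operators with Constant Coefficients}

Let $C_1$ be a large constant, fixed so as to accommodate the supports that occur in Section~\ref{pf33}. A \emph{bump at $(y,r)$} is a smooth function $\psi$ which vanishes outside $B(y,C_1r)$ and satisfies $\int\psi=0$ and $|X_I\psi|\le r^{-Q-w(I)}$ for $w(I)\le3s$.

\begin{lem}\label{frozen}
Let $\psi$ be a bump at $(y,r)$ with $r$ small, and let $\bar A\in\A$. There is a smooth function $\phi$ on a ball of fixed radius about $y$ such that, with $\rho=r+d(\cdot,y)$,
$$|L_{\bar A,0}\phi-\psi|\lesssim r\rho^{-Q},\qquad|X_I\phi|\lesssim r\rho^{1-Q-w(I)}$$
for all words $I$ of length at most three.
\end{lem}

\begin{proof}
By~\cite[Theorem 2.1]{Fo}, the operator $\bar L=\tr(\bar AY^2)+Y_0$ has a fundamental solution $\Gamma$ which is smooth off $0$ and homogeneous of degree $2-Q$. The bounds on $\Gamma$ are uniform in $\bar A$. Indeed, $\bar L$ is the image of $\sum Y_i^2+Y_0$ under the graded automorphism of $\G$ induced by $\bar A^{1/2}$.

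Put $\psi'(\xi)=r^Q\psi(\Phi_{y,r}\xi)J_y(\delta_r\xi)/J_y(0)$. This function has mean zero and is supported in a fixed ball. By (A2), it is bounded in $C^3$. Let $\phi'(\xi)=\int\psi'(\zeta)\Gamma(\zeta^{-1}\circ\xi)\,d\zeta$, so that $\bar L\phi'=\psi'$. With $w(\beta)=\sum\beta_aw(a)$, we claim that
$$|\partial^\beta\phi'(\xi)|\lesssim(1+\|\xi\|)^{1-Q-w(\beta)},\qquad|\beta|\le3 .$$
For bounded $\xi$, put the derivatives on $\psi'$. For large $\xi$, note that $k(\zeta,\xi)=\partial_\xi^\beta\Gamma(\zeta^{-1}\circ\xi)$ is jointly homogeneous of degree $2-Q-w(\beta)$. Hence $|k(\zeta,\xi)-k(0,\xi)|\lesssim\|\zeta\|\,\|\xi\|^{1-Q-w(\beta)}$, and we use the mean zero property.

Define $\phi$ by $\phi(\Phi_{y,r}\xi)=r^{2-Q}\phi'(\xi)$. At a point where $r+d(\cdot,y)=\rho$, use the chart $\Phi_{y,\rho}$. In that chart the derivatives of $\phi$ of order at most three are $O(r\rho^{1-Q})$. By (A2), this gives the bound for $X_I\phi$, and also
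$$L_{\bar A,0}\phi=r^{-Q}\psi'\circ\Phi_{y,r}^{-1}+O(r\rho^{-Q}).$$
The first term on the right is $\psi\,(1+O(r))$, which completes the proof.
\end{proof}

\subsection{Averaging Operators}\label{avg}

Fix $x_0$ and a small $R$. Let $S$ be the set of endpoints of finite chains $z_0,z_1,\dots$ with $d(x_0,z_0)<2R$ and $d(z_i,z_{i+1})<2^{-i}R$. Then $S$ is open and $B(x_0,2R)\subset S\subset B(x_0,4R)$. If $z$ is the endpoint of a chain, extended by repeating $z$, then $B(z_i,2^{-i}R)\subset S\cap B(z,2^{2-i}R)$. Hence $|S\cap B(z,r)|\approx r^Q$ for $z\in S$ and $r\le8R$. In this subsection and in Section~\ref{local}, integrals are over $S$, and bumps are functions on $S$.

Let $r_k=2^{3-k}R$, and let $\{x_i\}_{i\in I_k}$ be a maximal $r_k$-separated subset of $S$. Take cutoffs $\eta_i$ at scale $r_k$ which equal $1$ on $B(x_i,2r_k)$. Put $\chi_i=\eta_i/\sum_{j\in I_k}\eta_j$ and $c_i=\int\chi_i\approx r_k^Q$. The kernel
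$$E_k(y,z)=\sum_{i\in I_k}\chi_i(y)\chi_i(z)/c_i$$
is symmetric and has integral one in each variable. It is $O(r_k^{-Q})$, it vanishes unless $d(y,z)\lesssim r_k$, and it is $\gtrsim r_k^{-Q}$ when $d(y,z)\le r_k$.

For $\tau\in\{\frac14,\frac12\}$, let $a^\tau_{kj}$, $0\le j\le k$, be the probability weights proportional to $2^{-\tau(k-j)}$. Summing a geometric series, we find
\begin{equation}\label{T}
T_k^\tau(y,z):=\sum_{j\le k}a^\tau_{kj}E_j(y,z)\approx P_k^\tau(y,z):=\frac{r_k^\tau}{(r_k+d(y,z))^{Q+\tau}} .
\end{equation}
We omit $\tau$ when it equals $\frac12$, and we identify kernels with operators.

\begin{lem}\label{kernel}
Let $j\ge k$ and $y\in S$. Suppose that $|\K(z)|\le P_k(y,z)$, and that
$$|\K(z)-\K(z')|\le\frac{d(z,z')}{r_k}P_k(y,z)\quad\text{when }d(z,z')\le r_k .$$
Then $|T_j\K-\K|\lesssim2^{-(j-k)/2}P_k(y,\cdot)$. Moreover, the kernel of $T_kT_{k+1}\cdots T_j$ is comparable to $P_k$, uniformly in $j$.
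\end{lem}

\begin{proof}
Split $\int T_j(z,z')|\K(z')-\K(z)|\,dz'$ at $d(z,z')=r_k$. The near part is $\lesssim(r_j/r_k)^{1/2}P_k(y,z)$ by \eqref{T}. In the far part, $T_j\lesssim(r_j/r_k)^{1/2}P_k$. We then use
$$\int P_k(z,z')P_k(y,z')\,dz'\lesssim P_k(y,z),$$
which holds because one of $d(z,z')$ and $d(y,z')$ is at least $d(y,z)/2$.

A fixed multiple of $P=P_k(y,\cdot)$ satisfies the hypothesis, so $T_iP=(1+O(2^{-(i-k)/2}))P$ for $i>k$. Also $T_iP\gtrsim P$, since $T_i(z,\cdot)$ has mass $\gtrsim1$ on $B(z,r_i)$. The $T_i$ are positive operators and $\sum_i2^{-(i-k)/2}$ converges, so the last assertion follows.
\end{proof}

\section{The main local estimate}\label{local}

The next theorem says that nonnegative adjoint solutions are integrable to a power greater than one. No regularity of the coefficients is assumed.

\begin{thm}\label{weight}
There is $q>1$ with the following property. Let $R$ be small. Let $\mu\ge0$ and $\nu$ be finite Borel measures on $\overline B(x_0,R)$, with $\nu$ signed, and let $A(x)\in\A$ and $|b(x)|\le\Lambda$ be Borel functions. Suppose that
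\begin{equation}\label{adj}
\int L_{A(x),b(x)}\phi\,d\mu=\int\phi\,d\nu\qquad\text{for all smooth }\phi .
\end{equation}
Then $\mu$ has a density, and $\|\mu\|_{L^q}\lesssim R^{-Q/q'}(\|\mu\|+R^2\|\nu\|)$, where $q'=q/(q-1)$.
\end{thm}

We may assume that $\mu\ne0$ and $\|\mu\|+R^2\|\nu\|=1$. For $1<q\le2$ put
$$\theta_k=T_k\mu,\qquad m_i=\frac1{c_i}\int\chi_i\,d\mu,\qquad H_k=\sum_{i\in I_k}c_im_i^q .$$
Fix $J\ge1$. The constants in the following two lemmas do not depend on $J$ or $q$. The first lemma is the Carleson estimate for the coefficients.

\begin{lem}\label{carl}
There are functions $\alpha_k,e_k\ge0$ on $S$, for $0\le k<J$, such that every bump $\psi$ at $(y,r_k)$ satisfies $|\int\psi\,d\mu|\lesssim\alpha_k(y)\theta_k(y)+e_k(y)$, and
$$\int e_k\lesssim2^{-k/2},\qquad\sum_{k<J}\int\alpha_k^2\theta_k^q\lesssim\int\theta_{J-1}^q .$$
\end{lem}

\begin{lem}\label{entropy}
Let $\omega_k$ be measurable, and suppose that $|\int\psi\,d\mu|\lesssim\omega_k(y)$ for all $k<J$ and all bumps $\psi$ at $(y,r_k)$. Then
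$$\max_{j\le J}H_j\le H_0+C(q-1)\sum_{k<J}\int\omega_k^2\theta_k^{q-2}.$$
\end{lem}

We first deduce Theorem~\ref{weight} from the lemmas. A bump always satisfies $|\int\psi\,d\mu|\lesssim\theta_k(y)$, so we may take $\omega_k=\min(\theta_k,\alpha_k\theta_k+e_k)$. Then
$$\omega_k^2\theta_k^{q-2}\le2\alpha_k^2\theta_k^q+2e_k\theta_k^{q-1},\qquad\theta_k\lesssim r_k^{-Q}.$$
Let $H=\max_{j\le J}H_j$, which is finite. Jensen's inequality gives $\int(E_j\mu)^q\le H_j$, and hence $\int\theta_{J-1}^q\le H$. Also $H_0\lesssim R^{-Q(q-1)}$. Therefore
$$H\le C(q-1)H+CR^{-Q(q-1)}\sum_{k\ge0}2^{-k/2+kQ(q-1)} .$$
Choose $q$ so that $C(q-1)\le\frac12$ and $Q(q-1)\le\frac14$. Then $\int(E_J\mu)^q\lesssim R^{-Q(q-1)}$ for every $J$. Since $E_J\mu\to\mu$ weakly, the theorem follows.

\subsection{Proof of Lemma~\ref{carl}}

\emph{The martingale.} Put $\mu_J=\mu$ and $\mu_k=T_k\mu_{k+1}$ for $k<J$. For $k<J$ the measure $\mu_k$ has a density $w_k$, and $w_k\approx\theta_k$ by Lemma~\ref{kernel}. Define $A_J=A$ and $A_k\mu_k=T_k(A_{k+1}\mu_{k+1})$. Since $\A$ is convex, $A_k$ takes values in $\A$.

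Let $Z_J$ have law $\mu/\|\mu\|$. Given $Z_{k+1},\dots,Z_J$, let $Z_k$ have density $T_k(\cdot,Z_{k+1})$. By the Markov property, $A_k(Z_k)$ is the conditional expectation of $A(Z_J)$ given $Z_0,\dots,Z_k$. It is therefore a bounded martingale, whose differences we call $D_k$. Define
$$\alpha_k(y)^2=\sum_{j=k+1}^J2^{-(j-k)/2}\,\E\big[\,|A_j(Z_j)-A_k(Z_k)|^2\ \big|\ Z_k=y\big].$$
By Lemma~\ref{kernel}, the law of $Z_j$ given $Z_k=y$ is comparable to
\begin{equation}\label{law}
\theta_k(y)^{-1}P_k(y,z)\,d\mu_j(z).
\end{equation}

\emph{The bound for bumps.} If $2C_1r_k\ge R$, take $e_k=R^{-Q}$; the bound is then trivial. Suppose that $2C_1r_k<R$. A bump at $(y,r_k)$ either vanishes on $\overline B(x_0,R)$ or has compact support in $B(x_0,2R)$. In the second case apply Lemma~\ref{frozen} with $\bar A=A_k(y)$, and use the resulting $\phi$ in \eqref{adj}. With $\K=X^2\phi$ we obtain
$$\Big|\int\psi\,d\mu\Big|\lesssim\Big|\int\tr\big(\K(A-\bar A)\big)\,d\mu\Big|+e_k(y),$$
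where
$$e_k(y)=\int\frac{r_k\,d(\mu+R|\nu|)(z)}{(r_k+d(y,z))^Q}.$$
Here $\int e_k\lesssim(r_k/R)\log(2+R/r_k)\lesssim2^{-k/2}$.

Integrating the bounds for the third derivatives of $\phi$ along control curves shows that a fixed multiple of $\K$ satisfies the hypothesis of Lemma~\ref{kernel}. Put $N_j=(A_j-\bar A)\mu_j$, so that $N_j=T_jN_{j+1}$. By the symmetry of $T_j$,
$$\langle\K,N_J\rangle=\langle\K,N_{k+1}\rangle+\sum_{j=k+1}^{J-1}\langle\K-T_j\K,N_{j+1}\rangle .$$
Lemma~\ref{kernel}, \eqref{law} and the Cauchy--Schwarz inequality now give
$$|\langle\K,N_J\rangle|\lesssim\sum_{j=k+1}^J2^{-(j-k)/2}\int P_k(y,z)|A_j(z)-A_k(y)|\,d\mu_j(z)\lesssim\alpha_k(y)\theta_k(y).$$

\emph{The Carleson estimate.} The remaining inequality is homogeneous in $\mu$, so we may assume $\|\mu\|=1$. Put $U_k=\max_{i\le k}w_i(Z_i)$ and $V_k=U_k^{q-1}$, with $V_{-1}=0$. Orthogonality of martingale differences gives
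\begin{align*}
\sum_{k<J}\int\alpha_k^2\theta_k^q&\lesssim\sum_{k<i\le J}2^{-(i-k)/2}\,\E\big[|D_i|^2V_k\big]\lesssim\sum_{i=1}^J\E\big[|D_i|^2V_{i-1}\big]\\
&=\sum_{k<J}\E\Big[(V_k-V_{k-1})\sum_{i>k}|D_i|^2\Big]\lesssim\E\,V_{J-1}.
\end{align*}
In the last step we conditioned on $Z_0,\dots,Z_k$ and used that $A$ is bounded.

Let $\E'$ denote integration for the chain $Z_{J-1},\dots,Z_0$ when $Z_{J-1}$ is distributed according to Lebesgue measure on $S$. The kernels $T_k$ are symmetric with integral one. Hence, under $\E'$, each $Z_k$ has Lebesgue distribution and $w_k(Z_k)$ is a martingale. By the inequalities of H\"older and Doob,
$$\E\,V_{J-1}=\E'\big[w_{J-1}(Z_{J-1})\,U_{J-1}^{q-1}\big]\le(q')^{q-1}\int w_{J-1}^q .$$
Since $(q')^{q-1}\le e$, the lemma is proved.\qed

\subsection{Proof of Lemma~\ref{entropy}}\label{pf33}

Fix $k<J$. Below, $i$ runs over $I_k$ and $l$ runs over $I_{k+1}$. Put
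$$c_{il}=\int\chi_i\chi_l,\qquad\mu_{il}=\int\chi_i\chi_l\,d\mu,\qquad\Theta_k=T_k^{1/4}\mu,$$
and let $t_i=\Theta_k(x_i)$, $t_l=\Theta_k(x_l)$. For $a\ge0$ and $t>0$ we have
$$0\le a^q-t^q-qt^{q-1}(a-t)\le(q-1)t^{q-2}(a-t)^2 .$$
The upper bound follows from $x^{q-1}\le1+(q-1)(x-1)$. Apply the lower bound to $(m_i,t_i)$ and the upper bound to $(m_l,t_i)$. Since $\sum_i(c_{il}m_l-\mu_{il})=0$ for each $l$, we get
\begin{equation}\label{incr}
\begin{split}
H_{k+1}-H_k\le{}&(q-1)\sum_{i,l}c_{il}\,t_i^{q-2}(m_l-t_i)^2\\
&+q\sum_{i,l}(t_i^{q-1}-t_l^{q-1})(c_{il}m_l-\mu_{il}).
\end{split}
\end{equation}
For each $l$, only boundedly many $i$ contribute, and these satisfy $d(x_i,x_l)\lesssim r_k$.

Let $y\in S\cap B(x_l,r_{k+1}/2)$, and let $x$ be $x_i$ or $x_l$. The functions
$$E_k(x,\cdot)-\chi_l/c_l\qquad\text{and}\qquad r_k^{-Q}(c_{il}\chi_l/c_l-\chi_i\chi_l)$$
are bounded multiples of bumps at $(y,r_k)$. For $j<k$, the function $E_{j+1}(x,\cdot)-E_j(x,\cdot)$ is a bounded multiple of a bump at $(y,r_j)$. Put $\tilde\omega_k=\sum_{j\le k}a^{1/4}_{kj}\omega_j$. Telescoping in $j$, we obtain
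$$|t_i-m_l|+|t_l-m_l|+r_k^{-Q}|c_{il}m_l-\mu_{il}|\lesssim\tilde\omega_k(y).$$
By \eqref{T} we also have $t_i\approx t_l\approx\Theta_k(y)$. The balls $B(x_l,r_{k+1}/2)$ are disjoint, so \eqref{incr} yields
$$H_{k+1}-H_k\le C(q-1)\int\tilde\omega_k^2\,\Theta_k^{q-2}.$$

Since $\frac14<\frac12$, we have $\sum_ja^{1/4}_{kj}\theta_j\lesssim\Theta_k$. The function $(a,t)\mapsto a^2t^{q-2}$ is decreasing in $t$, and it is jointly convex for $1\le q\le2$. Hence
$$\tilde\omega_k^2\,\Theta_k^{q-2}\lesssim\sum_{j\le k}a^{1/4}_{kj}\,\omega_j^2\theta_j^{q-2}.$$
Summing over $k$ proves the lemma.\qed

\section{An estimate for the oscillation}

\begin{thm}\label{holder}
There is $\gamma\in(0,1)$ with the following property. Let $r$ be small, and let $u$ be continuous with $\M^-u\le\kappa$ and $\M^+u\ge-\kappa$ in $B(y,r)$, in the viscosity sense. Then
$$\osc_{B(y,\rho)}u\lesssim(\rho/r)^\gamma\Big(\sup_{B(y,r)}|u|+\kappa r^2\Big),\qquad0<\rho\le r .$$
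\end{thm}

The proof uses three lemmas. The first one is the dual form of Theorem~\ref{weight}.

\begin{lem}\label{density}
There are $\delta,c_1>0$ with the following property. Let $r$ be small, and let $u\ge0$ be a supersolution in $B=B(x,r)$ with $|\{u\le1\}\cap B|\le\delta|B|$. Then $u\ge\frac12$ on $B(x,c_1r)$.
\end{lem}

\begin{proof}
Let $f\ge0$ be continuous on $\overline B$, and let $t>Cr^{2-Q/q'}\|f\|_{L^{q'}}$ with $C$ large. We claim that some smooth $\phi$ satisfies $0<\phi<t$ and $\M^+\phi<-f$ on $\overline B$.

Suppose not. Regard the triples $(L_{A,b}\phi+f,\,-\phi,\,\phi-t)$ as continuous functions on the disjoint union of the three compact sets $\overline B\times\A\times\{|b|\le\Lambda\}$, $\overline B$ and $\overline B$. They form an affine space which misses the open cone of negative functions. The Hahn--Banach theorem gives measures $\Pi,\nu_1,\nu_2\ge0$, not all zero, such that
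$$\int L_{A,b}\phi\,d\Pi=\int\phi\,d(\nu_1-\nu_2)\quad\text{for all }\phi,\qquad\int f\,d\Pi\ge t\|\nu_2\| .$$
Let $\mu$ be the marginal of $\Pi$ on $\overline B$, and let $(A(x),b(x))$ be the barycenter of $\Pi$ over $x$. Then \eqref{adj} holds with $\nu=\nu_1-\nu_2$. Taking $\phi=1$ gives $\|\nu_1\|=\|\nu_2\|$, and \eqref{phi0} gives $\|\mu\|\lesssim r^2\|\nu_2\|$. In particular $\nu_2\ne0$. By Theorem~\ref{weight},
$$t\|\nu_2\|\le\int f\,d\mu\lesssim r^{2-Q/q'}\|f\|_{L^{q'}}\|\nu_2\| ,$$
which is a contradiction. This proves the claim.

Take a cutoff $0\le\eta\le1$ which is supported in $B(x,r/2)$, equals $1$ on $B(x,c_1r)$, and satisfies $\M^-\eta\ge-C'r^{-2}$. The set $E=\{u\le1\}\cap\overline B(x,r/2)$ is closed. If $\delta$ is small, the claim applies with $t=\frac12$ to a continuous majorant $f$ of $C'r^{-2}1_E$. A positive maximum of $\eta-\phi-u$ would be attained at an interior point which belongs to $E$. At that point $\M^-(\eta-\phi)\ge\M^-\eta-\M^+\phi>0$, which is impossible. Hence $u\ge\eta-\phi$.
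\end{proof}

Let $\Sigma\subset\G$ be the set of points reached from $0$ by finitely many forward flows of $\pm Y_1,\dots,\pm Y_m$ and $Y_0$. By Krener's theorem~\cite{Kr}, $\Sigma$ has nonempty interior. Fix a closed Euclidean ball $D\subset\Sigma$ of positive radius. By \eqref{dist}, for small $r$ each of the sets $\Phi_{y,r}(\pm D)$ contains a $d$-ball of radius $c_2r$.

\begin{lem}\label{prop}
For each $\eps>0$ there is $c>0$ with the following property. Let $r\le c^2$, and let $u\ge0$ be a supersolution in $B(y,r/c)$. If $u\ge1$ on $B(x,\eps r)$ for some $x\in\Phi_{y,r}(D)$, then $u\ge c$ on $B(y,cr)$.
\end{lem}

\begin{proof}
Suppose that there are counterexamples $u_n$ with $c=1/n$. Pass to a subsequence along which $\Phi_{y_n,r_n}^{-1}x_n\to g\in D$. Let $v$ be the lower half-relaxed limit of $\min(u_n\circ\Phi_{y_n,r_n},1)$. By (A2) and the stability of viscosity inequalities~\cite[\S6]{CIL}, $v$ is a nonnegative lower semicontinuous viscosity solution of
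$$\Pu^-(Y^2v)+Y_0v\le0\quad\text{in }\G .$$
We have $v(0)=0$, and $v(g)=1$ by \eqref{dist}. It therefore suffices to show that the closed set $Z=\{v=0\}$ contains $\Sigma$. We follow Bony~\cite{Bo}.

Let $z\in Z$, and let $h$ be smooth with $h(z)=0$ and $h\le0$ on $Z$ near $z$. Then
\begin{equation}\label{bony}
\Pu^-(Y^2h)(z)+Y_0h(z)\le0 .
\end{equation}
Otherwise $h'=h-|\cdot-z|^4$ is a strict subsolution on a small closed ball about $z$, and $h'<0$ on the part of $Z$ in its boundary. For small $t>0$ the function $v-th'$ then has an interior minimum, which is impossible.

Applying \eqref{bony} to $h+Kh^2$ and letting $K\to\infty$ gives $Y_ih(z)=0$ for $1\le i\le m$. By the theorem of Bony and Brezis~\cite{Re}, a closed set is forward invariant under a locally Lipschitz field $V$ if $Vh(z)\le0$ for all such $z$ and $h$. So $Z$ is invariant under the flows of all the fields $\sum_{i=1}^m a_iY_i$.

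Now define $\tilde h(\zeta\circ\sum_{i=1}^m a_ie_i)=h(\zeta)$, where $\zeta$ ranges over the points with $\zeta_i=z_i$ for $1\le i\le m$. By the invariance just proved, $\tilde h\le0$ on $Z$ near $z$. Also $d\tilde h(z)=dh(z)$ and $Y^2\tilde h(z)=0$. Thus \eqref{bony} gives $Y_0h(z)\le0$, and $Z$ is forward invariant under $Y_0$ as well.
\end{proof}

\begin{lem}\label{ink}
There is $\eps>0$ with the following property. Let $R$ be small, and let $u\ge0$ be a supersolution in $B(x_0,R/\eps)$ with $u>1$ on at least half of $B(x_0,R)$. Then $u\ge\eps$ on a ball of radius $\eps R$ centered in $B(x_0,2R)$.
\end{lem}

\begin{proof}
Let $E\subset B(x_0,2R)$ be an open set on which $u>t$. Call $B=B(x,r)$ \emph{full} if $x\in E$, $r\le R$ and $|B\setminus E|\le\delta|B|$. By Lemma~\ref{density}, $u\ge t/2$ on $B(x,c_1r)$ in that case.

Suppose that every full ball has radius less than some $r_*\le R/2$. For each $x\in E$ choose $r_x$ so that $B(x,r_x)$ is full and $B(x,2r_x)$ is not. Let $U=\bigcup_xB(x,2r_x)$. Vitali's covering lemma gives $|U\setminus E|\gtrsim\delta|E|$, so that $|U|\ge(1+c_3)|E|$ for some $c_3>0$.

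Let $n_0$ be an integer to be chosen. Let $1\le j\le n_0$ and $\rho=2^jr_x$. If $y\in\Phi_{x,\rho}(-D)$, then $x\in\Phi_{y,\rho}(D)$ by (A1). Lemma~\ref{prop} then gives $u(y)>c_4t$, where $c_4$ depends on $n_0$. Hence $u>c_4t$ on a ball $B_{x,j}\subset B(x,C\rho)$ of radius $c_2\rho$. Let $E'$ be the union of all the balls $B_{x,j}$, and let $h(y)$ be the distance from $y$ to the complement of $E'$.

Take $z\in B(x,2r_x)\setminus E'$. On the concentric half of $B_{x,j}$ we have $h(y)\approx d(y,z)\approx2^jr_x$. In particular, these half balls have bounded overlap as $j$ varies. Therefore
$$\int_{E'}h(y)^{-Q}\,1_{\{d(y,z)\le Ch(y)\}}\,dy\gtrsim n_0 .$$
Integrating in $z$ gives $n_0|U\setminus E'|\lesssim|E'|$, with a constant independent of $n_0$. We now fix $n_0$ so large that $|E'|\ge(1+c_3/2)|E|$. Note that $E'$ lies within distance $C_2r_*$ of $E$, where $C_2\ge1$ is a fixed constant.

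Start with $E=\{u>1\}\cap B(x_0,R)$, and repeat the step $E\mapsto E'$. There is a constant $j_0$ such that $j_0$ steps would produce a set of measure greater than $|B(x_0,2R)|$. If $r_*=R/(2j_0C_2)$, all these sets remain in $B(x_0,2R)$. So at some earlier step there is a full ball of radius at least $r_*$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{holder}]
Given a small $\rho$, choose a ball $B(x_0,2R)\subset\Phi_{y,\rho}(D)$ with $R=c_2\rho/2$. Let $T$ be a large constant. Let $a_-$ and $a_+$ be the infimum and supremum of $u$ on $B(y,T\rho)$, and take $\phi_0$ from \eqref{phi0} for this ball. The functions
$$u-a_-+\kappa(\sup\phi_0-\phi_0)\qquad\text{and}\qquad a_+-u+\kappa(\sup\phi_0-\phi_0)$$
are nonnegative supersolutions. If $a_+>a_-$, one of them exceeds $(a_+-a_-)/3$ on at least half of $B(x_0,R)$. By Lemmas~\ref{ink} and~\ref{prop}, that function is at least $c(a_+-a_-)$ on $B(y,c\rho)$. Thus
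$$\osc_{B(y,c\rho)}u\le(1-c)\osc_{B(y,T\rho)}u+C\kappa\rho^2,$$
and iteration proves the theorem.
\end{proof}

Theorem~\ref{holder} applies in particular to the fields $Y_i$ on $\G$. We denote its exponent in that case by $\gamma_0=\gamma_0(m,s,\lambda,\Lambda)$. By left translation and dilation, the estimate holds on \emph{all} balls of $\G$, with $\kappa=0$, for functions which satisfy
\begin{equation}\label{class}
\Pu^-(Y^2v)+Y_0v\le0\le\Pu^+(Y^2v)+Y_0v .
\end{equation}

\section{Proof of Theorems~\ref{main} and~\ref{transfer}}

Both theorems will be derived from the following Liouville theorem, which is proved in Section~\ref{last}. We write $\xi'=(\xi_1,\dots,\xi_m)$.

\begin{thm}\label{liou}
Let $\ell\in\{1,2\}$ and $0<\sigma<\ell+\gamma_0$, and let $G$ satisfy \eqref{ell}. Let $V$ be a viscosity solution of $G(Y^2V)+Y_0V=0$ in $\G$ with $|V(\xi)|\le C(1+\|\xi\|)^\sigma$. If $\ell=1$, then $V$ is an affine function of $\xi'$. If $\ell=2$, then there are constants $c_a$ such that
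$$V(\xi)=\sum_{w(a)=2}c_a\xi_a+W(\xi'),$$
where $W$ is a viscosity solution of $G(D^2W)+c_0=0$ in $\R^m$.
\end{thm}

We treat two cases together. In the first, $\ell=1$ and $\alpha<\gamma_0$. In the second, $\ell=2$, $F(\cdot,p,z,x)$ lies in a Liouville class $\F$, and $\alpha<\min(\gamma_0,\alpha_0)$. Constants may now depend on $\alpha$ and $\F$. After dividing $u$ by a constant, we may assume that $|u|\le1$ and $\kappa\le1$. For a polynomial $P$ on $\G$, let $|P|$ be the largest absolute value of its coefficients.

\emph{Step 1: choice of scales.} Fix a small $R_0$. For $\rho\le R_0$ put
$$\mathcal E(u,y,\rho)=\min_{\deg P\le\ell}\ \sup_{\|\xi\|\le\rho}|u(\Phi_y\xi)-P(\xi)| ,$$
and let $P_\rho$ be a minimizer. Let $\vartheta(r)$ be the supremum of $\rho^{-\ell-\alpha}\mathcal E(u,y,\rho)$ over $r\le\rho\le R_0$, all $y$ near the base point, and all normalized pairs $(F,u)$. This function is finite and nonincreasing. We shall prove that it is bounded.

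On $\{\|\xi\|\le\rho\}$ we have $|P_{2\rho}(\xi)-P_\rho(\xi)|\lesssim\vartheta(\rho)\rho^{\ell+\alpha}$. Hence
\begin{equation}\label{coef}
\text{the coefficients of degree $j$ in $P_{2\rho}-P_\rho$ are }O(\vartheta(\rho)\rho^{\ell+\alpha-j}).
\end{equation}
Summing over dyadic scales, we get
\begin{equation}\label{growth}
\sup_{\|\xi\|\le T\rho}|u\circ\Phi_y-P_\rho|\lesssim\vartheta(\rho)(T\rho)^{\ell+\alpha},\qquad1\le T\le R_0/(2\rho),
\end{equation}
and
\begin{equation}\label{size}
|P_\rho|\lesssim1+\sum_{i\ge0,\ 2^i\rho\le R_0}\vartheta(2^i\rho)(2^i\rho)^\alpha .
\end{equation}

Suppose that $\vartheta$ is unbounded. Then there are $F_n,u_n,y_n$ and $\rho_n\to0$ such that
$$\vartheta_n:=\vartheta(\rho_n)\to\infty,\qquad\mathcal E(u_n,y_n,\rho_n)\ge\tfrac12\vartheta_n\rho_n^{\ell+\alpha}.$$
Let $P_n$ be the corresponding minimizers. Splitting the sum in \eqref{size} at a fixed scale $r'$ gives $|P_n|\lesssim1+\vartheta(r')+\vartheta_n(r')^\alpha$. As $r'$ is arbitrary, $|P_n|=o(\vartheta_n)$. Define
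$$v_n(\xi)=\frac{u_n(\Phi_{y_n,\rho_n}\xi)-P_n(\delta_{\rho_n}\xi)}{\vartheta_n\rho_n^{\ell+\alpha}} .$$
By \eqref{growth}, $|v_n(\xi)|\lesssim(1+\|\xi\|)^{\ell+\alpha}$ on sets which exhaust $\G$. On $\{\|\xi\|\le1\}$, the uniform distance from $v_n$ to every polynomial of degree at most $\ell$ is at least $\frac12$.

\emph{Step 2: the limit equation.} Put $\pi_n=P_n\circ\Phi_{y_n}^{-1}$ and $t_n=\vartheta_n\rho_n^{\ell+\alpha-2}$, so that $t_n\ge\vartheta_n\rho_n^\alpha$. Define
$$G_n(M)=t_n^{-1}\big[F_n(X^2\pi_n+t_nM,X\pi_n,\pi_n,y_n)+X_0\pi_n\big],$$
where $\pi_n$ and its derivatives are evaluated at $y_n$. Each $G_n$ satisfies \eqref{ell}, and it lies in $\F$ when $\ell=2$. The functions $X_I\pi_n$, $w(I)\le2$, differ from their values at $y_n$ by $O(|P_n|\,d(\cdot,y_n))$.

Let $Y_i^n$ be the pullback of $\rho_n^{w(i)}X_i$ by $\Phi_{y_n,\rho_n}$. Under this change of variables, $X^2u_n$, $Xu_n$, $u_n$ and $X_0u_n$ become
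$$X^2\pi_n+t_n(Y^n)^2v_n,\quad X\pi_n+t_n\rho_nY^nv_n,\quad\pi_n+t_n\rho_n^2v_n,\quad X_0\pi_n+t_nY^n_0v_n .$$
By \eqref{F1} and \eqref{F2}, on each bounded set $v_n$ satisfies, in the viscosity sense,
\begin{equation}\label{approx}
\big|G_n((Y^n)^2v_n)+Y_0^nv_n\big|\le\eps_n\big(1+|Y^nv_n|+|(Y^n)^2v_n|\big).
\end{equation}
Here, with a constant depending on the set,
$$\eps_n\lesssim\rho_n^\alpha+(1+|P_n|)\rho_n^\alpha/t_n\le\rho_n^\alpha+(1+|P_n|)/\vartheta_n\longrightarrow0 .$$

The $v_n$ are bounded on the Euclidean unit ball. For a fixed large $K$, therefore, $v_n-K|\xi|^2$ has an interior maximum there, and $v_n+K|\xi|^2$ has an interior minimum. Using \eqref{approx} at these points shows that $G_n(0)$ is bounded.

Fix $T\ge1$. On $B(y_n,T\rho_n)$ we have
$$F_n(X^2\pi_n,X\pi_n,u_n,x)+X_0\pi_n=t_n(G_n(0)+o(1)).$$
By \eqref{F1}, it follows that $\M^-(u_n-\pi_n)\le Ct_n$ and $\M^+(u_n-\pi_n)\ge-Ct_n$ on this ball for large $n$. Theorem~\ref{holder} and \eqref{dist} show that the $v_n$ are equicontinuous on bounded sets.

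Along a subsequence, $v_n\to V$ and $G_n\to G$ locally uniformly. By \eqref{approx} and (A2), $V$ is a viscosity solution of $G(Y^2V)+Y_0V=0$ in $\G$, and $|V(\xi)|\lesssim(1+\|\xi\|)^{\ell+\alpha}$. Apply Theorem~\ref{liou}. When $\ell=2$ we have $G+c_0\in\F$, so $W$ is a polynomial of degree at most two. In both cases $V$ is a polynomial of degree at most $\ell$. This contradicts the last statement of Step 1, and so $\vartheta$ is bounded.

\emph{Step 3: H\"older continuity of the derivatives.} By \eqref{coef}--\eqref{size}, the polynomials $P_\rho$ converge along dyadic scales to a polynomial $P_y$ with $|P_y|\lesssim1$. The smooth function $u_y=P_y\circ\Phi_y^{-1}$ satisfies
$$|u(x)-u_y(x)|\lesssim d(x,y)^{\ell+\alpha}.$$

Let $r=d(x,y)$ be small, and put $g=u_x-u_y$. All Euclidean derivatives of $g$ are bounded, and $|g|\lesssim r^{\ell+\alpha}$ on $B(x,r)$. By Taylor's formula, on a fixed ball $g\circ\Phi_{x,r}$ is the sum of a polynomial of degree at most $\ell$ and a remainder whose $C^2$ norm is $O(r^{\ell+1})$. All norms on these polynomials are equivalent, so $g\circ\Phi_{x,r}$ is $O(r^{\ell+\alpha})$ in $C^2$. Put $g_I(x)=X_Iu_x(x)$. By (A2),
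\begin{equation}\label{whitney}
|g_I(x)-X_Iu_y(x)|\lesssim d(x,y)^{\ell+\alpha-w(I)},\qquad w(I)\le\ell .
\end{equation}

Thus each $g_I$ is bounded and H\"older continuous of order $\alpha$. If $x=\exp(tX_i)y$, then $d(x,y)\le|t|^{1/w(i)}$. When $w(i)+w(I)\le\ell$, the right side of \eqref{whitney} is therefore $o(t)$, and so $X_ig_I=g_{(i,I)}$. The empty word gives $g_\emptyset=u$. Hence $X_Iu=g_I$ for $w(I)\le\ell$, and a covering of $\overline{\Omega'}$ gives the $C_X^{\ell,\alpha}$ estimate.

If $\ell=2$, the functions $\rho^{-2}(u-u_y)\circ\Phi_{y,\rho}$ tend to $0$ as $\rho\to0$. They satisfy \eqref{approx}, with $t_n=1$ and with $u_y$ in place of $\pi_n$. In the limit we obtain \eqref{eq} at $y$. This proves Theorem~\ref{main}(i) and Theorem~\ref{transfer}.

\emph{Step 4: the three classes.} If $G$ is concave or convex, satisfies \eqref{ell}, and has $G(0)=0$, then viscosity solutions of $G(D^2W)=0$ in $\R^m$ satisfy
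$$[D^2W]_{C^{\alpha_0}(\{|x|<T\})}\le CT^{-2-\alpha_0}\sup_{|x|<2T}|W| ,$$
with $\alpha_0$ and $C$ depending only on $m,\lambda,\Lambda$; see~\cite[Theorem 6.6]{CC}. For $m=1$ the estimate is trivial for every $G$. For $m=2$ it holds for every $G$ by Nirenberg's theorem~\cite{Ni}, \cite[\S17.3]{GT}. There one passes from classical to viscosity solutions by smoothing $G$ and the boundary values and using the comparison principle.

The normalization $G(0)=0$ is achieved by subtracting a multiple of $|x|^2$ from $W$. Letting $T\to\infty$, we see that the concave functions, the convex functions and, for $m\le2$, all functions satisfying \eqref{ell} form Liouville classes. Theorem~\ref{main}(ii) now follows from Theorem~\ref{transfer}.\qed

\section{Proof of Theorem~\ref{liou}}\label{last}

We first check that the difference of two viscosity solutions $V_1,V_2$ of $G(Y^2V)+Y_0V=0$ satisfies \eqref{class}. In coordinates, $Y^2\phi=\varsigma^TD^2\phi\,\varsigma+\beta(D\phi)$, where the matrix $\varsigma$ and the linear map $\beta$ are polynomial in $\xi$. Let $V_1-V_2-\phi$ have a strict local maximum at $\xi_*$, and maximize
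$$V_1(\xi)-V_2(\zeta)-\phi(\xi)-|\xi-\zeta|^2/(2\eps)$$
near $(\xi_*,\xi_*)$. As $\eps\to0$, the maximum points satisfy $\xi,\zeta\to\xi_*$ and $|\xi-\zeta|^2/\eps\to0$.

Put $p=(\xi-\zeta)/\eps$. By~\cite[Theorem 3.2]{CIL}, there are a limiting superjet $(p+D\phi,M+D^2\phi)$ of $V_1$ at $\xi$ and a limiting subjet $(p,M')$ of $V_2$ at $\zeta$ such that
$$\langle Ma,a\rangle-\langle M'a',a'\rangle\le3|a-a'|^2/\eps\qquad\text{for all }a,a'.$$
Consequently $\varsigma(\xi)^TM\varsigma(\xi)-\varsigma(\zeta)^TM'\varsigma(\zeta)\le o(1)I$. The terms that are linear in $p$ differ by $O(|\xi-\zeta|^2/\eps)$. Subtracting the two viscosity inequalities and using \eqref{ell}, we get $\Pu^+(Y^2\phi)+Y_0\phi\ge0$ at $\xi_*$. The other half of \eqref{class} follows by symmetry.

We now descend through the layers of $\G$. Let $\ell\le k\le s$, and suppose that $V$ depends only on the coordinates of weight at most $k$. This is true for $k=s$. Let $w(a)=k$. By the Campbell--Hausdorff formula, the points $\xi+he_a$, $(he_a)\circ\xi$ and $\xi\circ(he_a)$ differ only in coordinates of weight greater than $k$. So $V$ takes the same value at all three.

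Put $v_h(\xi)=V(\xi+he_a)-V(\xi)$. It is the difference of $V$ and a left translate of $V$, so it satisfies \eqref{class}. It also depends only on the coordinates of weight at most $k$. We claim that for every $b\in[0,1)$,
\begin{equation}\label{boot}
\sup_{\|\xi\|\le T}|v_h(\xi)|\le C_b\,(|h|/T^k)^b\,T^\sigma\qquad\text{for }T\ge1,\ |h|\le T^k .
\end{equation}
For $b=0$ this is the growth hypothesis. Suppose that it holds for $b$, and let $b'<1$ satisfy $b'\le b+\gamma_0/k$. We have
$$v_{2h}(\xi)-2v_h(\xi)=v_h(\xi\circ(he_a))-v_h(\xi),\qquad d(\xi,\xi\circ(he_a))\lesssim|h|^{1/k}.$$
Apply the H\"older estimate to $v_h$ on a ball of radius comparable to $T$. For $\|\xi\|\le T$ this gives
$$|v_h(\xi)|\le\tfrac12|v_{2h}(\xi)|+C(|h|/T^k)^{b'}T^\sigma .$$
Iterate this inequality until $2^j|h|\approx T^k$. Since $b'<1$, the resulting geometric series converges, and we obtain \eqref{boot} for $b'$. Finitely many such steps prove the claim.

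Because $\sigma<k+\gamma_0$, we can choose $b<1$ with $\sigma-kb<\gamma_0$. For fixed $h$ and $\rho$, the H\"older estimate and \eqref{boot} give
$$\osc_{B(0,\rho)}v_h\le C(h,\rho)\,T^{\sigma-kb-\gamma_0}\longrightarrow0\qquad\text{as }T\to\infty .$$
So $v_h$ is a constant. This constant is additive and continuous in $h$, and hence $v_h=c_ah$.

If $k>\ell$, then $\sigma<k$. The bound $|V(he_a)|\le C(1+|h|)^{\sigma/k}$ then forces $c_a=0$. Thus $V$ depends only on the coordinates of weight at most $k-1$, and the induction continues. When we reach $k=\ell$, we conclude that $V-\sum_{w(a)=\ell}c_a\xi_a$ depends only on the coordinates of weight less than $\ell$. This settles the case $\ell=1$.

For $\ell=2$ it remains to identify the equation for $W$. If $w(a)=2$, the $a$-th coordinate of $\xi\circ(t\sum_{i=1}^m b_ie_i)$ is affine in $t$, so $Y^2\xi_a=0$. Also $Y_0\xi_a$ equals $1$ for $a=0$, and it vanishes for the other $a$ of weight two. For a smooth function $\phi(\xi')$ we have $Y^2\phi=D^2\phi$ and $Y_0\phi=0$. Testing $V$ with $\sum_{w(a)=2}c_a\xi_a+\phi(\xi')$ shows that $G(D^2W)+c_0=0$ in the viscosity sense.\qed

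\end{document}
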